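# The exact decorrelation rate of crossings, and exceptional times, for the high-temperature Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tassion and Vanneuville found the time scale at which crossing events of the Ising model on the triangular lattice decorrelate under Glauber dynamics, for all $\beta<\beta_c$. For the same temperatures we determine the covariance itself up to constant factors. The estimate holds for times up to a multiple of the size of the box, and for all times on a torus. Its exponential factor is given exactly by the spectral gap. We also determine the correlations of arm events. As a consequence, there are exceptional times with an infinite $+$ cluster, and we give a formula for their Hausdorff dimension, which lies in $[1/2,1)$.

## 1. Introduction

### 1.1 Setting

Identify the triangular lattice $\mathbb T$ with $\mathbb Z^2$, where neighbours differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Distances are measured in the sup norm $\|\cdot\|$. The rhombus $\Lambda_r(x)$ is the ball of radius $r$ about $x$, and $\Lambda_r=\Lambda_r(0)$.

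Fix $0<\beta<\beta_c$. We consider the zero-field Ising model on a graph $G$, which is one of:

- the box $\Lambda_N$ with free boundary conditions;
- the torus $\mathbb T_N=\mathbb T/(2N+1)\mathbb Z^2$, with vertex set $\Lambda_N$;
- the plane $\mathbb T$, with its unique Gibbs measure $\mu$.

Let $(\sigma_t)_{t\ge0}$ be the stationary heat-bath Glauber dynamics on $G$, in which each site is updated at rate 1. Let $f_n$ be the indicator of the event $\mathsf{Cross}_n$ that a $+$ path crosses $\Lambda_n$ from left to right. We study
$$\Gamma_n^G(t)=\operatorname{Cov}\big(f_n(\sigma_0),f_n(\sigma_t)\big)=\mathbb P(\sigma_0,\sigma_t\in\mathsf{Cross}_n)-\tfrac14 .$$

As in [TV25], let $\alpha_n$ be the probability, for the model on $\Lambda_{2n}$, that four paths of alternating signs join neighbours of $0$ to $\partial\Lambda_n$. Put
$$\varepsilon_n=\frac1{n^2\alpha_n},\qquad \ell(t)=\min\{n\ge1:\ \varepsilon_n\le t\},\qquad \ell(0)=\infty .$$
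Let $A_1(m,n)$ be the event that a $+$ path crosses the annulus $\{m\le\|z\|\le n\}$. Let $A_4(m,n)$ be the event that four paths of alternating signs cross it. Put $\theta_n=\mu(A_1(1,n))$.

### 1.2 Previous results

The best known result is due to Tassion and Vanneuville [TV25, Theorem 1.6]. For $G=\Lambda_{2n}$, the covariance $\Gamma^G_n(t_n)$ tends to $0$ if $t_n/\varepsilon_n\to\infty$, and to $1/4$ if $t_n/\varepsilon_n\to0$. Their proof gives
$$\Gamma^G_n(t)\le C(\varepsilon_n/t)^c+Cn^{-c}$$
with an unspecified small $c>0$. This locates the threshold, but it does not identify even the exponent of the covariance beyond the threshold.

More is known for Bernoulli percolation ($\beta=0$). Noise sensitivity was proved in [BKS], and the existence of exceptional times in [SS]. Garban, Pete and Schramm [GPS] found the covariance up to constants and the dimension of the exceptional times. A non-spectral proof, which covers all arm events, is in [TV23].

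To our knowledge, neither the order of the covariance nor the existence of exceptional times was known for any $\beta\in(0,\beta_c)$. Broman and Steif [BS] studied dynamical stability for Ising models that are not critical for percolation.

### 1.3 New results

Throughout, the constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\beta$. Let $\gamma$ be the $L^2$ spectral gap of the dynamics in the plane, and let $\gamma_N$ be the gap on $\mathbb T_N$. Define
$$\Psi_n(t)=\Big(\frac{n\alpha_n}{r\alpha_r}\Big)^2,\qquad r=\min\{n,\ell(t)\}.$$

**Theorem 1.** *There is $a=a(\beta)>0$ such that, for $G=\Lambda_{2n}$ and for $G=\mathbb T$,*
$$\Gamma_n^G(t)\asymp\Psi_n(t)\,e^{-\gamma t}\qquad\text{for all } n\ge1,\ 0\le t\le an .$$
*For $G=\mathbb T_{2n}$ we have $\Gamma_n^G(t)\asymp\Psi_n(t)e^{-\gamma_{2n}t}$ for all $n\ge1$ and all $t\ge0$. Moreover $|\gamma_N-\gamma|\le C/N$.*

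In particular, $\Gamma_n^G(t)\asymp n^2\alpha_n^2e^{-\gamma t}$ for $1\le t\le an$, with no polynomial correction in $t$. In the box and in the plane we do not determine the order for $t>an$, where the covariance is already exponentially small in $n$.

The next result is the Ising analogue of the main spectral estimate of [GPS].

**Corollary 2.** *On $\mathbb T_{2n}$, let $\mathcal L$ be the generator. Let $\rho_n(\lambda)$ be the squared norm of the projection of $f_n$ on the eigenspaces of $-\mathcal L$ with eigenvalues in $(0,\lambda]$. Then $\rho_n(\lambda)\asymp\Psi_n(1/\lambda)$ for all $\lambda\ge\gamma_{2n}$.*

In the plane, write $Q_t(A)=\mathbb P(\sigma_0,\sigma_t\in A)$.

**Theorem 3.** *Let $t>0$ and $n\ge2m$, and let $A$ be $A_1(m,n)$ or $A_4(m,n)$.*

*(a) If $n\le\ell(t)$, then $Q_t(A)\asymp\mu(A)$.*

*(b) If $m\ge\ell(t)$, then $1\le Q_t(A)/\mu(A)^2\le1+C(\ell(t)/m)^c$, uniformly in $n$.*

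*Consequently, for $n\ge\ell(t)$,*
$$Q_t(A_4(1,n))\asymp\frac{\alpha_n^2}{\alpha_{\ell(t)}},\qquad Q_t(A_1(1,n))\asymp\frac{\theta_n^2}{\theta_{\ell(t)}}.\tag{1}$$

Part (a) is a routine consequence of the methods of [TV25]. The new content is (b).

**Theorem 4.** *In the plane, let $\mathcal X$ be the set of times at which there is an infinite $+$ cluster. For every $\beta<\beta_c$, almost surely $\mathcal X$ is non-empty and*
$$\dim_H\mathcal X=1-\limsup_{n\to\infty}\frac{\log\theta_n}{\log\varepsilon_n}\in\big[\tfrac12,1\big).$$

The static exponents are expected to be those of Bernoulli percolation (see [BCM], and [Fe] for a recent heuristic derivation of Cardy's formula). With those values the dimension would be $31/36$, and the covariance would behave like $n^{-1/2}t^{-2/3}$ for $\varepsilon_n\le t\le1$. We neither prove nor use these values, and we do not assume that exponents exist.

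### 1.4 Method

In [TV23], a differential inequality for arm events is integrated up to the time at which the two configurations are independent. For the Ising model there is no such time, and the inequalities of [TV25] are available only up to a small time $\tau$.

We replace the missing boundary condition by the log-Sobolev inequality. It bounds $\log(Q_\tau(A)/\mu(A)^2)$ by the logarithmic derivative of $Q_t(A)$ at the single time $\tau$ (Section 3). This yields Theorem 3 (Section 4). Together with a sharp treatment of pivotal sites near the boundary, it yields Theorem 1 at short times (Section 5).

For long times we apply the same entropy inequality to the gradient of the slowest eigenfunction. This lets us show that $f_n$ has a component of order $n\alpha_n$ along that eigenfunction (Section 6). Theorem 4 is proved in Section 7.

## 2. Notation and known results

Unless stated otherwise we work in the plane, and $\Gamma_n=\Gamma_n^{\mathbb T}$. An event is *local* if it depends on finitely many spins. The event $\mathrm{Piv}_x(A)$ is the event that flipping the spin at $x$ changes $1_A$.

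Radii are rounded to integers. An arm event whose outer radius is less than twice its inner radius is, by convention, the sure event. The letters $U,V,W$ range over $1,2,4,8,\dots$ We write $\pi_{m,n}(t)=Q_t(A_4(m,n))$ and $\pi_n=\pi_{1,n}$.

### 2.1 The dynamics

Let $\nabla_xg$ be the value of $g$ with the spin at $x$ set to $+$, minus its value with that spin set to $-$. Let $D_xg$ be $g$ minus its conditional expectation given all spins other than the one at $x$. Then $D_x$ is an orthogonal projection in $L^2$, and
$$D_xg=c_x\,\sigma(x)\,\nabla_xg,$$
where the flip rate $c_x$ takes values in $[c,1]$. The generator, semigroup and Dirichlet form are
$$\mathcal L=-\sum_xD_x,\qquad P_t=e^{t\mathcal L},\qquad \mathcal E(g,h)=\sum_x\langle D_xg,D_xh\rangle,\qquad \mathcal E(g)=\mathcal E(g,g).$$
By the spectral theorem, $t\mapsto Q_t(A)$ is non-increasing, convex, and smooth for $t>0$, and $\mu(A)^2\le Q_t(A)\le\mu(A)$.

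We couple different initial conditions in the usual monotone way, using common Poisson clocks and uniform variables. A disagreement can spread only along a path whose clocks ring in order. The probability that such a path of $k$ steps starts (or ends) at a given site before time $t$ is at most
$$(6t)^k/k!\le e^{-k}\qquad\text{for }t\le k/50.\tag{2}$$

We use four general theorems.

**(F1)** [DRT, Theorem 1.2]. With $+$ boundary conditions on $\Lambda_r$, the mean of $\sigma(0)$ is at most $Ce^{-cr}$.

**(F2)** [BD, Theorem 1.1]. A finite ferromagnetic Ising model satisfies a log-Sobolev inequality whose constant is bounded in terms of $\beta$, the maximal degree and the susceptibility. By (F1), the susceptibility is bounded on boxes and tori. So there is $K=K(\beta)$ such that, on every $\Lambda_N$ and $\mathbb T_N$,
$$\operatorname{Ent}(g^2)\le K\,\mathcal E(g).$$
In particular $\gamma_N\ge2/K$. The test function $\sigma(0)$ shows that $\gamma_N\le1$.

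**(F3)** [MO, Theorem 3.1]. For attractive finite-range dynamics, (F1) implies uniform exponential ergodicity in infinite volume. Thus $\|P_ts_x\|_\infty\le Ce^{-ct}$, where $s_x(\sigma)=\sigma(x)$.

**(F4)** [DRT, Theorem 1.1]. Let $f$ be an increasing $\{0,1\}$-valued function of finitely many spins. Suppose it is computed by a decision tree that queries $x$ with probability $\delta_x$. For a monotonic measure, such as a marginal of $\mu$,
$$\operatorname{Var}f\le\sum_x\delta_x\operatorname{Cov}(f,s_x).$$

**Lemma 5.** *Let $N\ge2n$ and $t\le n/200$. The laws of $(\sigma_0,\sigma_t)$ restricted to $\Lambda_n$, for $G=\Lambda_N$, $\mathbb T_N$ and $\mathbb T$, are within total variation distance $Ce^{-cn}$ of each other.*

*Proof.* On $\Lambda_{2n-1}$, the three stationary measures lie stochastically between the measures with $-$ and $+$ boundary conditions. By (F1), they can be coupled to agree on $\Lambda_{3n/2}$ outside an event of probability $Ce^{-cn}$. Now run the dynamics with the same clocks and uniforms, and apply (2) at each site of $\Lambda_n$. ∎

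### 2.2 Domains and counting events

A *domain* $\mathcal D$ is one of the following closed regions of $\mathbb R^2$. Each has two *targets*.

- The square $[-n,n]^2$. Its targets are its left and right sides.
- The annulus $\{m\le\|z\|\le n\}$, or its intersection with the closed upper half-plane, where $n\ge2m$. The targets are the parts with $\|z\|=m$ and $\|z\|=n$.

Clusters of $\mathcal D$ use only edges contained in $\mathcal D$. A cluster is *crossing* if it meets both targets. Let $\mathcal N^\pm$ be the number of crossing $\pm$ clusters. A *counting event* is an event determined by $(\mathcal N^+,\mathcal N^-)$.

By planar duality, two crossing clusters of the same sign are separated by crossings of the opposite sign. So $\mathsf{Cross}_n$, $A_1(m,n)$ and $A_4(m,n)=\{\mathcal N^+\ge2\}=\{\mathcal N^-\ge2\}$ are counting events.

In the half-annulus, $H_j(m,n)=\{\mathcal N^++\mathcal N^-\ge j\}$ is the event that there are $j$ alternating arms. The four coordinate half-planes are equivalent under symmetries of $\mathbb T$.

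### 2.3 Results of Tassion and Vanneuville

There are $\tau,\kappa\in(0,1)$ such that the following hold for $0\le t\le\tau$. The references in brackets are to [TV25].

**(T1)** [Proposition 4.8]. For local $A$ and $t>0$,
$$-\partial_tQ_t(A)\lesssim\sum_xQ_t(\mathrm{Piv}_x(A)).$$
If $A$ is increasing, the two sides are comparable.

**(T2)** [Proposition 5.1]. If $A$ depends on $\Lambda_r(x)$, and the local event $B$ depends on the complement of $\Lambda_{2r}(x)$, then $Q_t(A\cap B)\lesssim Q_t(A)Q_t(B)$.

**(T3)** [Sections 2.1.2 and 2.2.3]. A rectangle of fixed aspect ratio is crossed by a $+$ path with probability bounded below, whatever the spins outside its dilation by a fixed factor greater than 1. Also, $Q_t(A\cap B)\ge Q_t(A)Q_t(B)$ for increasing $A$ and $B$.

**(T4)** [Proposition 6.2]. For $j\in\{1,4\}$ and $k\le m\le n$,
$$Q_t(A_j(k,n))\asymp Q_t(A_j(k,m))\,Q_t(A_j(m,n)).$$

**(T5)** [Appendix A.2 and the proof of Lemma 6.13]. For $m\le n$,
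$$\mu(A_4(m,n))\asymp\frac{\alpha_n}{\alpha_m}\gtrsim\Big(\frac mn\Big)^{2-\kappa},\qquad \mu(H_3(m,n))\lesssim\Big(\frac mn\Big)^2,\qquad \mu(A_1(m,n))\lesssim\Big(\frac mn\Big)^\kappa.$$

**(T6)** [Corollary 6.12]. For $x\in\Lambda_{n/2}$, $\;Q_t(\mathrm{Piv}_x(\mathsf{Cross}_n))\gtrsim\pi_n(t)$.

**(T7)** [Proposition 7.1]. For $n\ge m\ge\ell(t)$, $\;\pi_{m,n}(t)\lesssim(m/n)^{2+\kappa}$.

These results are stated in [TV25] for finite boxes, with uniform constants. They pass to the plane by Lemma 5 and [TV25, Proposition 5.5]. That proposition says that, for an event depending on $\Lambda_n$, enlarging the box beyond $\Lambda_{2n}$ changes the two-time probability by a bounded factor. The derivatives in (T1) converge by convexity.

The cited proposition for (T4) is the case $j=4$. The case $j=1$ is the usual gluing argument from (T2) and (T3), because the gluing event $B$ is increasing and $Q_t(B)\ge\mu(B)^2\gtrsim1$. By (T3)–(T5), changing a radius by a bounded factor changes $Q_t(A_j(m,n))$ by a bounded factor. We use this without comment.

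By (T5), $(n/m)^\kappa\lesssim\varepsilon_m/\varepsilon_n\lesssim(n/m)^2$ for $m\le n$. Hence, for $0<t\le s\le1$,
$$\varepsilon_{\ell(t)}\asymp t,\qquad \ell(\varepsilon_n)\asymp n,\qquad (t/s)^{1/\kappa}\lesssim\frac{\ell(s)}{\ell(t)}\lesssim(t/s)^{1/2}.\tag{3}$$
Since $\mu(A_4(m,n))^2\le\pi_{m,n}(\tau)$ and $\ell(\tau)$ is a constant, (T5) and (T7) also give
$$(m/n)^2\lesssim\Big(\frac{n\alpha_n}{m\alpha_m}\Big)^2\lesssim(m/n)^\kappa\qquad(m\le n).\tag{4}$$

## 3. An entropy inequality

The use of Jensen's inequality below goes back to Falik and Samorodnitsky [FS].

**Lemma 6.** *On $\Lambda_N$ and $\mathbb T_N$, every function $g\not\equiv0$ satisfies*
$$\log\frac{\|g\|_2^2}{\|g\|_1^2}\le K\,\frac{\mathcal E(g)}{\|g\|_2^2}.\tag{5}$$
*In the plane, every non-empty local event $A$ satisfies, for $t>0$,*
$$\log\frac{Q_t(A)}{\mu(A)^2}\le-K\,\partial_t\log Q_t(A),\qquad Q_t(A)-\mu(A)^2\le-K\,\partial_tQ_t(A).\tag{6}$$

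*Proof.* Normalise so that $\|g\|_2=1$. Jensen's inequality for the probability measure with density $g^2$ gives
$$\log\|g\|_1=\log\int_{\{g\ne0\}}|g|^{-1}g^2\ \ge\ -\int g^2\log|g|\ =\ -\tfrac12\operatorname{Ent}(g^2).$$
So (5) follows from (F2).

On $\Lambda_N$, take $g=P_{t/2}1_A$. Then $\|g\|_1$ is the probability of $A$, $\|g\|_2^2$ is the two-time probability, and $\mathcal E(g)$ is minus its time derivative. Letting $N\to\infty$, and using Lemma 5 and convexity, gives the first inequality in (6). The second follows from $1-1/z\le\log z$. ∎

## 4. Pivotal sites and arm events

Let $x$ be a site of a domain $\mathcal D$. Put $R=R_x=n$ if $\mathcal D$ is the square, and $R=R_x=\|x\|$ otherwise. Set
$$u=u_x=\min\{R,\,1+\operatorname{dist}(x,\partial\mathcal D)\},\qquad v=v_x=\min\{R,\,1+\operatorname{dist}(x,\text{corners of }\mathcal D)\}.$$
Thus $1\le u\le v\le R$. Let $y$ be a site of $\partial\mathcal D$ nearest to $x$. Define three events:

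- $E_x^4$ is $A_4(1,u/100)$, centred at $x$.
- $E_x^3$ is $H_3(2u,v/100)$, centred at $y$, in the half-plane that coincides with $\mathcal D$ near $y$.
- $E_x^1$ is the event that a monochromatic path crosses the annulus of radii $v$ and $R/10$ about $x$.

The event $E_x^3$ is non-trivial only if $v\ge400u$. In that case all corners are at distance at least $v/2$ from $y$. Then $B=\mathcal D\cap(y+[-v/100,v/100]^2)$ is a half-square, and $B\cap\partial\mathcal D$ is its side $F$ through $y$.

Put $E_x=E_x^4\cap E_x^3\cap E_x^1$. This event depends only on $\Lambda_{R/10}(x)\setminus\{x\}$.

**Lemma 7.** *For every counting event $A$ of $\mathcal D$, $\;\mathrm{Piv}_x(A)\subset E_x$.*

*Proof.* By symmetry, suppose that flipping $x$ changes $\mathcal N^+$. Give $x$ the spin $+$ and let $\mathcal C$ be its cluster. Then $\mathcal C$ is crossing, and the number of crossing components of $\mathcal C\setminus\{x\}$ is not 1. One target, say $J$, is at distance at least $R/4$ from $x$. Call the other one $J'$. Since $\mathcal C$ meets $J$, the event $E_x^1$ holds.

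If $E_x^4$ is non-trivial, then $x\notin\partial\mathcal D$. Whether the number of crossing components is 0 or at least 2, two different components of $\mathcal C\setminus\{x\}$ reach $\partial\mathcal D$. They give two distinct crossing $+$ clusters in the annulus defining $E_x^4$. So $E_x^4$ holds.

Finally suppose $v\ge400u$. Call a component of $\mathcal C\setminus\{x\}$ *large* if it leaves $B$. A component that meets $J$ is large, so there is at least one large component. Each large component contains a crossing of the half-annulus defining $E_x^3$. If there are two large components, duality gives a $-$ crossing between these two crossings, and $E_x^3$ holds.

Otherwise let $\mathcal C'$ be the only large component. No other component can be crossing, so $\mathcal C'$ is not crossing either. It meets $J$, so it misses $J'$. But $\mathcal C$ meets $J'$ and $\mathcal C\setminus\mathcal C'\subset B$, which forces $F\subset J'$. Thus $\mathcal C'$ misses $F$. By duality, the half-annulus has a $-$ crossing on each side of the $+$ crossing, and again $E_x^3$ holds. ∎

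Let $\mathcal S(U,V)$ be the set of sites with $u_x\in[U,2U)$ and $v_x\in[V,2V)$. These sites are within $4V$ of a corner and within $4U$ of a side, so
$$|\mathcal S(U,V)|\lesssim UV.\tag{7}$$

For an annulus or half-annulus of inner radius $m$, put $w(t)=t^{-1}(\ell(t)/m)^{\kappa/2}$ and $w(0)=\infty$. By (3),
$$w(\tau)+\int_t^\tau w(s)\,ds\lesssim(\ell(t)/m)^{\kappa/2}\qquad(0<t\le\tau).\tag{8}$$

**Lemma 8.** *For an annulus or half-annulus $\mathcal D$ with radii $m$ and $n$, and for $0\le t\le\tau$,*
$$\sum_{x\in\mathcal D}Q_t(E_x)\lesssim\min\{1/\varepsilon_n,\ w(t)\}.$$

*Proof.* The events $E^4_x$, $E^3_x$, $E^1_x$ depend on sites whose distance from $x$ lies in $[1,u/100]$, $[u,v/50]$, $[v,R/10]$ respectively. By (T2), (T5) and $Q_t\le\mu$,
$$Q_t(E_x)\lesssim\pi_u(t)\,(u/v)^2\,(v/R)^\kappa .$$
Using (7) and $\kappa<1$, we get
$$\sum_{x:\,R_x\in[W,2W)}Q_t(E_x)\lesssim\sum_{U\le V\le W}U^2\pi_U(t)\,\frac UV\Big(\frac VW\Big)^\kappa\lesssim\sum_{U\le W}U^2\pi_U(t)\Big(\frac UW\Big)^\kappa.\tag{9}$$
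Now $U^2\pi_U(t)\lesssim1/\varepsilon_U\lesssim(U/n)^\kappa/\varepsilon_n$. Summing (9) over $W\le n$ gives the first bound.

For the second bound, (3), (T4) and (T7) give
$$U^2\pi_U(t)\lesssim t^{-1}\min\{1,(\ell(t)/U)^\kappa\}\le t^{-1}(\ell(t)/U)^{\kappa/2}.$$
So (9) is at most $Ct^{-1}(\ell(t)/W)^{\kappa/2}$. Sum this over $W>m/2$. ∎

**Proof of Theorem 3.** Let $A=A_j(m,n)$ with $j\in\{1,4\}$. By Lemma 7,
$$\mathrm{Piv}_x(A)\subset E_x\cap A_j(m,R_x/2)\cap A_j(2R_x,n).$$
Apply (T2) first about $x$ and then about $0$, and use (T4). This gives $Q_s(\mathrm{Piv}_x(A))\lesssim Q_s(E_x)Q_s(A)$. By Lemma 8,
$$\sum_xQ_s(\mathrm{Piv}_x(A))\lesssim Q_s(A)\min\{1/\varepsilon_n,w(s)\}\qquad(0\le s\le\tau).\tag{10}$$
By (T1), it follows that $-\partial_s\log Q_s(A)\lesssim\min\{1/\varepsilon_n,w(s)\}$.

Let $t\le\tau$. If $n\le\ell(t)$, integration over $[0,t]$ gives $\log(\mu(A)/Q_t(A))\lesssim t/\varepsilon_n\lesssim1$. This is (a). For arbitrary $m$ and $n$, (6) and (8) give
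$$\log\frac{Q_t(A)}{\mu(A)^2}=\log\frac{Q_\tau(A)}{\mu(A)^2}+\log\frac{Q_t(A)}{Q_\tau(A)}\lesssim w(\tau)+\int_t^\tau w(s)\,ds\lesssim\Big(\frac{\ell(t)}m\Big)^{\kappa/2}.$$
This proves (b). Splitting at radius $\ell(t)$ with (T4) gives (1).

For $t>\tau$ we have $\ell(t)\asymp1$ and $\mu(A)^2\le Q_t(A)\le Q_\tau(A)$. Then (a) concerns only bounded $n$, while (b) and (1) follow from the last display at time $\tau$. ∎

## 5. Crossings at short times

In [TV25], the bound on the contribution of sites near the boundary decays only like a small power of $n$. That is too weak for Theorem 1. To improve it, we show that half-plane arm events decorrelate too.

We first need the bound on the half-plane two-arm probability that is classical for Bernoulli percolation. We derive it from the three-arm bound.

**Lemma 9.** *For $m\le n$, $\;\mu(H_2(m,n))\lesssim m/n$.*

*Proof.* Consider the interfaces between $+$ and $-$ in the closed upper half-plane. They are disjoint simple curves, which can end only on boundary edges. The event $H_2$ provides an interface arc crossing the half-annulus, and two disjoint crossing arcs imply $H_3$.

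Let $L\ge100$ be an integer, to be fixed below, and let $n\ge L^3m$. Call a boundary edge *long* if an interface starts there and reaches distance $n/2$ from it. Call it *isolated* if it is long and no other boundary edge within distance $n/L$ is long. Among $\lfloor n/L\rfloor$ consecutive edges, at most one is isolated. By translation invariance, a given edge is isolated with probability at most $2L/n$.

Suppose that $H_2(m,n)$ holds, while $H_3(m,Lm)$ and $H_3(2n/L,n/4)$ both fail. Continue a crossing arc beyond its inner end. It cannot return to radius $Lm$, since $H_3(m,Lm)$ fails. So it ends on a boundary edge in $\Lambda_{Lm}$, and this edge is long. The edge is also isolated, because a second long edge within distance $n/L$ would give $H_3(2n/L,n/4)$.

Write $h(m,n)=\mu(H_2(m,n))$. By (T2) at $t=0$ and (T5), we obtain
$$h(m,n)\le CL^2\,\frac mn+CL^{-2}\,h(3Lm,n)+CL^{-2}\,h\big(m,n/(2L)\big),$$
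with $C$ independent of $L$. So $b(m,n)=(n/m)h(m,n)$ satisfies
$$b(m,n)\le CL^2+\frac{C'}L\Big(b(3Lm,n)+b\big(m,n/(2L)\big)\Big).$$
Fix $L\ge4C'$. Since $b(m,n)\le L^3$ when $n<L^3m$, induction on $n/m$ shows that $b$ is bounded. ∎

For fixed $t$, write $\bar m=\max\{m,\ell(t)\}$. When $t=0$, ratios of barred quantities are read as 1.

**Lemma 10.** *For $j\in\{2,3\}$, $0\le t\le\tau$ and $m\le n$,*
$$Q_t(H_j(m,n))\lesssim(m/n)^{j-1}\,(\bar m/\bar n)^{j-1-\kappa}.$$

*Proof.* If $n\le\ell(t)$, use $Q_t\le\mu$ together with Lemma 9 and (T5).

Next suppose $m\ge\ell(t)$. By (T1) and Lemmas 7 and 8, $-\partial_sQ_s(H_j(m,n))\lesssim w(s)$. So (6) and (8) give, for every $L\ge2$,
$$Q_t(H_j(m,Lm))\le CL^{-2(j-1)}+C(\ell(t)/m)^{\kappa/2}.$$
If $m\ge L^{8/\kappa}\ell(t)$, the right side is at most $2CL^{-2(j-1)}$. For such $m$, apply (T2) to the half-annuli with radii $(3L)^im$ and $L(3L)^im$, for $0\le i<k$. This gives
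$$Q_t\big(H_j(m,(3L)^km)\big)\le\big(C'L^{-2(j-1)}\big)^k\le(3L)^{-k(2(j-1)-\kappa)},$$
once $L$ is fixed large enough. Discarding a bounded number of scales at each end, we get $Q_t(H_j(m,n))\lesssim(m/n)^{2(j-1)-\kappa}$ for all $n\ge m\ge\ell(t)$.

If $m<\ell(t)<n$, split at radius $\ell(t)$ using (T2), and combine the two cases. ∎

From now on, $\mathrm{Piv}_x$ means $\mathrm{Piv}_x(\mathsf{Cross}_n)$, and $u_x$, $v_x$, $\mathcal S(U,V)$ refer to the square.

**Proposition 11.** *For $0\le t\le\tau$ and $U\le V\le n$,*
$$\sum_{x\in\mathcal S(U,V)}Q_t(\mathrm{Piv}_x)\lesssim n^2\pi_n(t)\Big(\frac Un\Big)^{1+\kappa}\frac{\bar n}{\bar V}.\tag{11}$$
*Consequently $-\Gamma_n'(t)\asymp n^2\pi_n(t)$ for $0<t\le\tau$.*

The last upper bound is mentioned without proof in [TV25, Remark 6.14].

*Proof.* Let $z$ be the corner nearest to $x$, so that $\|x-z\|\le v_x$. Suppose $x$ is pivotal. When its spin is $+$, it lies on a left-right $+$ crossing. When its spin is $-$, it lies on a top-bottom $-$ crossing. The square is contained in a coordinate half-plane through $z$, so $H_2(2v_x,n)$ holds about $z$. This event depends only on sites at distance at least $v_x$ from $x$.

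By Lemma 7, the events $E_x^4$ and $E_x^3$ hold too. So for $x\in\mathcal S(U,V)$, (T2) and Lemma 10 give
$$Q_t(\mathrm{Piv}_x)\lesssim\pi_U(t)\cdot\Big(\frac UV\Big)^2\Big(\frac{\bar U}{\bar V}\Big)^{2-\kappa}\cdot\frac Vn\Big(\frac{\bar V}{\bar n}\Big)^{1-\kappa}.$$
To compare $\pi_U$ with $\pi_n$, use Theorem 3(a) below radius $\ell(t)$ and $Q_t\ge\mu^2$ above it. With (T4) and (T5), this gives
$$\pi_U(t)\lesssim\pi_n(t)\,(n/U)^{2-\kappa}\,(\bar n/\bar U)^{2-\kappa}.$$
Combining these two bounds with (7) yields (11).

Since $\bar n/\bar V\le n/V$, the right side of (11) is at most $n^2\pi_n(t)(U/n)^\kappa(U/V)$. Its sum over $U\le V\le n$ is $O(n^2\pi_n(t))$. The last assertion now follows from (T1) and (T6). ∎

**Proposition 12.** *For large $n$ and $0\le t\le\tau/2$, $\;\Gamma_n(t)\asymp\Psi_n(t)$.*

*Proof.* First suppose $\ell(t)\le n$. For $s\in[t,\tau]$, Proposition 11, (1) and (3) give
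$$-\Gamma_n'(s)\asymp\frac{n^2\alpha_n^2}{\alpha_{\ell(s)}}\asymp\frac{\Psi_n(s)}s .$$
By (3) and (4), $\Psi_n(s)\lesssim(t/s)^{\kappa/2}\Psi_n(t)$, and $\Psi_n(s)\asymp\Psi_n(t)$ if $s\le2t$. By (6), $\Gamma_n(\tau)\le-K\Gamma_n'(\tau)$. Hence
$$\Psi_n(t)\lesssim\int_t^{2t}-\Gamma_n'(s)\,ds\le\Gamma_n(t)\le-K\Gamma_n'(\tau)+\int_t^\tau-\Gamma_n'(s)\,ds\lesssim\Psi_n(t).$$

Now suppose $\ell(t)>n$. Then $\Psi_n(t)=1$, and $t<\varepsilon_n\le\tau/2$ because $n$ is large. The first case applies at time $\varepsilon_n$, and $\ell(\varepsilon_n)\asymp n$. So $1/4\ge\Gamma_n(t)\ge\Gamma_n(\varepsilon_n)\gtrsim1$. ∎

## 6. The slowest mode and the proof of Theorem 1

In Lemmas 13 and 14 we work on the torus $\mathbb T_N$, $N\ge2$, and $\mu$ denotes its Ising measure.

**Lemma 13.** *There is an increasing, translation-invariant function $\phi$ with $-\mathcal L\phi=\gamma_N\phi$ and $\|\phi\|_2=1$. For every $x$ it satisfies*
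$$\|\nabla_x\phi\|_1\asymp\|\nabla_x\phi\|_2\asymp1/N .$$

The existence of an increasing eigenfunction is due to Nacu [Na]. Inequality (12) below is of Bochner type, in the spirit of [BCDP].

*Proof.* Let $\Pi$ be the projection on the $\gamma_N$-eigenspace. For centred $g$ we have $\Pi g=\lim_{t\to\infty}e^{\gamma_Nt}P_tg$. So $\Pi$ maps centred increasing functions to increasing functions.

Let $M=\sum_xs_x$, and let $\psi\ne0$ lie in the eigenspace. For large $b$, both $bM\pm\psi$ are increasing, and hence so are $b\,\Pi M\pm\psi$. If $\Pi M$ were zero, then $\psi$ would be constant, which is impossible. So we may take $\phi=\Pi M/\|\Pi M\|_2$.

Suppose $x$ and $y$ are not adjacent, possibly with $x=y$. By the Markov property, the projections $D_x$ and $D_y$ commute. So for every $g$,
$$\|D_yD_xg\|_2^2=\langle D_xg,D_yg\rangle.$$
If $x$ and $y$ are adjacent, then
$$\|D_yD_xg\|_2^2-\langle D_xg,D_yg\rangle\le\tfrac32\|D_xg\|_2^2+\tfrac12\|D_yg\|_2^2 .$$
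Each site has six neighbours, so summing over ordered pairs gives
$$\sum_x\mathcal E(D_xg)\le\|\mathcal Lg\|_2^2+12\,\mathcal E(g).\tag{12}$$

Take $g=\phi$. By translation invariance, $\|D_x\phi\|_2^2=\gamma_N/(2N+1)^2$ and
$$\mathcal E(D_x\phi)\le(\gamma_N+12)\|D_x\phi\|_2^2\le13\,\|D_x\phi\|_2^2.$$
Now (5) gives $\|D_x\phi\|_2^2\le e^{13K}\|D_x\phi\|_1^2$. The lemma follows, since $\gamma_N\asymp1$ and $|D_x\phi|\asymp|\nabla_x\phi|$ pointwise. ∎

**Lemma 14.** *If $2n\le N\le6n$, then $\langle f_n,\phi\rangle\gtrsim n\alpha_n$.*

*Proof.* We have
$$\gamma_N\langle f_n,\phi\rangle=\mathcal E(f_n,\phi)=\sum_x\mu\big(c_x^2\,\nabla_xf_n\,\nabla_x\phi\big),$$
and all the terms are non-negative. Fix $x\in\Lambda_{n/2}$, and put $h=\nabla_xf_n=1_{\mathrm{Piv}_x}$ and $k=\nabla_x\phi$. It suffices to prove that $\mu(hk)\gtrsim\alpha_n/N$.

*Freezing the spin at $x$.* Let $\nu=\mu(\,\cdot\mid\sigma(x)=-1)$. Let $S_t$ be the semigroup of the dynamics in which $x$ is frozen at $-1$. It is reversible with respect to $\nu$.

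By finite energy, $\nu(g)\asymp\mu(g)$ for every $g\ge0$ that does not depend on $\sigma(x)$. So, for every $g$ that does not depend on $\sigma(x)$,
$$\operatorname{Var}_\nu g\lesssim\operatorname{Var}_\mu g\lesssim\sum_{y\ne x}\mu\big((\nabla_yg)^2\big)\lesssim\sum_{y\ne x}\nu\big((\nabla_yg)^2\big).$$
Thus the spectral gap of $S_t$ is bounded below by a constant.

On $\{\sigma(x)=-1\}$ we have two pointwise bounds:
$$P_th\ge e^{-t}S_th,\qquad k\ge\nabla_xP_t\phi\ge e^{-t}S_tk.\tag{13}$$
The first follows by restricting to the event that the clock at $x$ does not ring before time $t$. For the second, note that $\nabla_xP_t\phi=e^{-\gamma_Nt}k\le k$. Then couple monotonically the dynamics $\sigma^\pm$ started with spin $\pm$ at $x$. The difference $\phi(\sigma_t^+)-\phi(\sigma_t^-)$ is always non-negative. It is at least $k(\sigma_t^-)$ if the clock at $x$ has not rung.

In particular, (13) and irreducibility show that $k>0$ everywhere. This settles the case of bounded $n$, so assume that $n$ is large.

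*Decorrelating $h$ and $k$.* In the plane, $\mathrm{Piv}_x$ has probability at least $c\alpha_n$ by (T6). By Lemma 7 and (1), $Q_\tau(\mathrm{Piv}_x)\lesssim\pi_n(\tau)\lesssim\alpha_n^2$. Since $\alpha_n\gtrsim n^{-2}$, Lemma 5 transfers both bounds to the torus. With (13), we get
$$\|S_{\tau/2}h\|_{L^2(\nu)}\lesssim\|P_{\tau/2}h\|_{L^2(\mu)}\lesssim\alpha_n\lesssim\nu(h).$$
By Lemma 13, $\|k\|_{L^2(\nu)}\asymp\nu(k)\asymp1/N$. The spectral gap of $S_t$ therefore gives, for $T\ge\tau$,
$$\nu(h\,S_Tk)=\nu\big(S_{\tau/2}h\cdot S_{T-\tau/2}k\big)\ge(1-Ce^{-cT})\,\nu(h)\,\nu(k).$$
Fix $T=T(\beta)$ with $Ce^{-cT}\le1/2$. By (13),
$$\mu(hk)\gtrsim\nu(hk)\ge e^{-T}\nu(h\,S_Tk)\gtrsim\alpha_n/N.\qquad∎$$

**Proof of Theorem 1.** By (4), $\Psi_n(t)\gtrsim n^{-2}$ for all $t$, and $\Psi_n(t)\asymp n^2\alpha_n^2$ for $t\ge\tau/2$.

*The torus.* Let $2n\le N\le6n$. We claim that
$$\Gamma_n^{\mathbb T_N}(t)\asymp\Psi_n(t)\,e^{-\gamma_Nt}\qquad\text{for all }t\ge0.\tag{14}$$
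For large $n$ and $t\le\tau/2$, this follows from Proposition 12 and Lemma 5. For large $n$ and $t\ge\tau/2$, the spectral theorem and Lemma 14 give
$$n^2\alpha_n^2\,e^{-\gamma_Nt}\lesssim\langle f_n,\phi\rangle^2e^{-\gamma_Nt}\le\Gamma_n^{\mathbb T_N}(t)\le e^{-\gamma_N(t-\tau/2)}\,\Gamma_n^{\mathbb T_N}(\tau/2)\lesssim n^2\alpha_n^2\,e^{-\gamma_Nt}.$$
For bounded $n$, use $\langle f_n,\phi\rangle^2e^{-\gamma_Nt}\le\Gamma_n^{\mathbb T_N}(t)\le e^{-\gamma_Nt}$. This proves (14).

*The box and the plane.* Since $\gamma_N\le1$, the right side of (14) is at least $cn^{-2}e^{-t}$. Choose $a\le1/200$ so small that the error in Lemma 5 is $o(n^{-2}e^{-an})$. Then, for large $n$ and $G\in\{\Lambda_{2n},\mathbb T\}$,
$$\Gamma_n^G(t)\asymp\Psi_n(t)\,e^{-\gamma_Nt}\qquad(0\le t\le an,\ \ 2n\le N\le6n).\tag{15}$$

The left side does not depend on $N$. Taking $t=an$ shows that $|\gamma_N-\gamma_{N'}|\lesssim1/n$ for $N,N'\in[2n,6n]$. Summing over dyadic scales, we see that $\gamma_N$ converges to a limit $\gamma_*$, with $|\gamma_N-\gamma_*|\lesssim1/N$. So (15) holds with $\gamma_*$ in place of $\gamma_N$. It extends to bounded $n$, because $\Gamma_n^G$ is positive and continuous on $[0,an]$.

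*Identification of $\gamma_*$.* The gap $\gamma$ is the largest constant such that
$$\operatorname{Cov}(g(\sigma_0),g(\sigma_t))\le e^{-\gamma t}\operatorname{Var}g$$
for all $t\ge0$ and all square-integrable $g$ in the plane. For local $g$, Lemma 5 lets us pass to the limit in the corresponding inequality on $\mathbb T_N$. Local functions are dense, so $\gamma\ge\gamma_*$. Conversely,
$$n^{-2}e^{-\gamma_*an}\lesssim\Gamma_n(an)\le e^{-\gamma an}$$
for all $n$, so $\gamma\le\gamma_*$. ∎

**Proof of Corollary 2.** Write $\Gamma=\Gamma_n^{\mathbb T_{2n}}$, so that $\Gamma(t)=\int e^{-\lambda t}\,d\rho_n(\lambda)$. The upper bound is
$$\rho_n(\lambda)\le e\,\Gamma(1/\lambda)\lesssim\Psi_n(1/\lambda).$$
For $\lambda\ge L\ge1$, Theorem 1, (3) and (4) give
$$\rho_n(\lambda)\ge\Gamma(L/\lambda)-e^{1-L}\,\Gamma(1/\lambda)\ge\big(cL^{-2/\kappa}-Ce^{-L}\big)\Psi_n(1/\lambda).$$
Fix $L$ so that the bracket is positive. For $\gamma_{2n}\le\lambda\le L$, Lemma 14 gives
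$$\rho_n(\lambda)\ge\langle f_n,\phi\rangle^2\gtrsim n^2\alpha_n^2\asymp\Psi_n(1/\lambda).\qquad∎$$

## 7. Exceptional times

We return to the plane. To use (1), we need a static inequality between $\theta_n$ and $\varepsilon_n$. For Bernoulli percolation, the use of decision trees to bound the number of pivotal sites from below is standard (see [GS]).

**Lemma 15.** *For all $n\ge1$, $\;\theta_n^2\gtrsim\varepsilon_n$.*

*Proof.* By FKG and spin-flip symmetry, the annulus with radii $m$ and $n$ is crossed by paths of both signs with probability at most $\mu(A_1(m,n))^2$.

By (T3), with probability bounded below, $\Lambda_{2n}$ has left-right crossings of both signs. An interface between them meets the vertical axis. So one of $O(n/m)$ boxes of radius $m$ centred on that axis has arms of both signs to distance $n$. Hence $\mu(A_1(m,n))^2\gtrsim m/n$. By (T4),
$$\theta_m^2\lesssim\theta_n^2\,n/m\qquad(m\le n).$$

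Compute $f_n$ by exploring the interface from a corner of the square, in the usual way. A queried site $x$ is adjacent to this interface, so it has arms of both signs to distance $u_x-1$. Therefore
$$\delta_x\lesssim\theta_{u_x}^2\lesssim\theta_n^2\,n/u_x.\tag{16}$$

Next we compare covariances with pivotal probabilities. By (2), $\|\nabla_yP_ts_x\|_\infty\le2e^{-\|x-y\|}$ for $t\le\|x-y\|/50$. By (F3), the same norm is at most $Ce^{-ct}$ for all $t$. Since $|D_yf_n|\le1_{\mathrm{Piv}_y}$,
$$\operatorname{Cov}(f_n,s_x)=\int_0^\infty\sum_y\langle D_yf_n,D_yP_ts_x\rangle\,dt\lesssim\sum_ye^{-c\|x-y\|}\mu(\mathrm{Piv}_y).\tag{17}$$

We have $u_y\le u_x(1+\|x-y\|)$, so $\sum_xe^{-c\|x-y\|}/u_x\lesssim1/u_y$. Now (F4), (16), (17) and the case $t=0$ of (11) give
$$\frac14\lesssim\theta_n^2\sum_y\frac n{u_y}\,\mu(\mathrm{Piv}_y)\lesssim\frac{\theta_n^2}{\varepsilon_n}\sum_{U\le V\le n}\Big(\frac Un\Big)^\kappa\lesssim\frac{\theta_n^2}{\varepsilon_n}.\qquad∎$$

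**Proof of Theorem 4.** Let $\zeta=\limsup_n\log\theta_n/\log\varepsilon_n$. Lemma 15 gives $\zeta\le1/2$. The bounds $\theta_n\lesssim n^{-\kappa}$ and $\varepsilon_n\ge n^{-2}$ give $\zeta\ge\kappa/2>0$.

It remains to show that $\dim_H\mathcal X=1-\zeta$. We use the moment method of [SS]. Put
$$X_n=\{t\in[0,1]:\sigma_t\in A_1(1,n)\},\qquad X=\bigcap_nX_n\subset\mathcal X.$$

*Upper bound.* Let $I\subset[0,1]$ be an interval of length at most $\varepsilon_n$. If $X_n$ meets $I$, then either $A_1(1,n)$ holds at the left endpoint of $I$, or a site pivotal for $A_1(1,n)$ flips during $I$. By stationarity and the case $s=0$ of (10),
$$\mathbb P(X_n\cap I\ne\emptyset)\le\theta_n+\varepsilon_n\sum_x\mu\big(\mathrm{Piv}_x(A_1(1,n))\big)\lesssim\theta_n.$$
So $X$ is covered by intervals of length $\varepsilon_n$ whose expected number is $O(\theta_n/\varepsilon_n)$.

If $d>1-\zeta$, then $\liminf_n\varepsilon_n^{d-1}\theta_n=0$. By Fatou's lemma, $X$ almost surely has zero $d$-dimensional Hausdorff measure. The set $\mathcal X$ is covered by countably many space-time translates of $X$, so $\dim_H\mathcal X\le1-\zeta$.

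*Lower bound.* Fix $0<d<1-\zeta$. For all $n$ and all $t>0$,
$$Q_t(A_1(1,n))\lesssim\theta_n^2/\theta_{\ell(t)}.$$
This is (1) when $n\ge\ell(t)$, and it follows from $Q_t\le\mu$ otherwise. By (3) and the definition of $\zeta$, for every $\eta>0$ there is $c_\eta>0$ with $\theta_{\ell(t)}\ge c_\eta t^{\zeta+\eta}$ for $t\le1$.

Let $\nu_n$ be $\theta_n^{-1}$ times Lebesgue measure on $X_n$, and let
$$I_n=\iint|t-s|^{-d}\,d\nu_n(t)\,d\nu_n(s).$$
Then $\mathbb E\,\nu_n([0,1])=1$, and
$$\mathbb E\big[\nu_n([0,1])^2\big]\le\mathbb E\,I_n\lesssim\int_0^1\frac{t^{-d}}{\theta_{\ell(t)}}\,dt<\infty,$$
uniformly in $n$. By the Paley–Zygmund and Markov inequalities, there are $p>0$ and $b<\infty$ such that, for every $n$,
$$\mathbb P\big(\nu_n([0,1])\ge1/2,\ I_n\le b\big)\ge p .$$

With probability at least $p$, this event occurs for infinitely many $n$. In that case, a subsequential weak limit of the corresponding measures is non-zero, has finite $d$-energy, and is supported on $\bigcap_n\overline{X_n}$. By Frostman's criterion, this set has dimension at least $d$. Each $X_n$ is a finite union of intervals, so this set differs from $X$ by a countable set. Hence $\dim_HX\ge d$ with probability at least $p$.

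Since $\gamma>0$, the stationary process is mixing. So almost surely some integer time shift of this event occurs, and $\dim_H\mathcal X\ge d$. Let $d\uparrow1-\zeta$. ∎

## References

[BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, *J. Funct. Anal.* 232 (2006).

[BCM] A. Bálint, F. Camia, R. Meester, The high temperature Ising model on the triangular lattice is a critical percolation model, arXiv:0806.3020.

[BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for near critical Ising models, *Comm. Pure Appl. Math.* 77 (2024); arXiv:2202.02301.

[BKS] I. Benjamini, G. Kalai, O. Schramm, Noise sensitivity of Boolean functions and applications to percolation, *Publ. Math. IHÉS* 90 (1999).

[BS] E. Broman, J. Steif, Dynamical stability of percolation for some interacting particle systems and ε-movability, *Ann. Probab.* 34 (2006).

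[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019); arXiv:1705.03104.

[Fe] Y. Feng, A heuristic derivation of Cardy's formula for the high-temperature Ising model, arXiv:2611.35535.

[FS] D. Falik, A. Samorodnitsky, Edge-isoperimetric inequalities and influences, *Combin. Probab. Comput.* 16 (2007).

[GPS] C. Garban, G. Pete, O. Schramm, The Fourier spectrum of critical percolation, *Acta Math.* 205 (2010).

[GS] C. Garban, J. Steif, *Noise Sensitivity of Boolean Functions and Percolation*, Cambridge University Press, 2014.

[MO] F. Martinelli, E. Olivieri, Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case, *Comm. Math. Phys.* 161 (1994).

[Na] Ş. Nacu, Glauber dynamics on the cycle is monotone, *Probab. Theory Related Fields* 127 (2003).

[SS] O. Schramm, J. Steif, Quantitative noise sensitivity and exceptional times for percolation, *Ann. of Math.* 171 (2010).

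[TV23] V. Tassion, H. Vanneuville, Noise sensitivity of percolation via differential inequalities, *Proc. London Math. Soc.* 126 (2023); arXiv:2011.04572.

[TV25] V. Tassion, H. Vanneuville, Noise sensitivity of crossings for high temperature Ising model, arXiv:2505.11457.
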